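\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Tp}{\mathbb{T}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\e}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\cof}{\operatorname{cof}}

\title[Porous media equation]{Loss of compactness for smooth solutions of the incompressible porous media equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the unforced incompressible porous media equation with zero or vanishing diffusion. Given any planar unstable Muskat datum with an analytic graph interface, we construct smooth 3-D solutions whose initial values converge strongly to it, and which converge weakly to an entropy solution of Otto's relaxed equation. For the flat interface the solutions are 2-D and the time interval is arbitrary. As a consequence, the vanishing diffusion limit is neither compact nor unique.
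\end{abstract}

\maketitle

\section{Introduction}

The density $\rho$ of a fluid that filters through a porous medium under gravity obeys
\begin{equation}\label{ipm}
\partial_t\rho+\nabla\cdot(\rho v)=\kappa\Delta\rho,\qquad \nabla\cdot v=0,\qquad v=-\nabla p-\rho e.
\end{equation}
Here $v$ is the velocity, $p$ the pressure, $e$ the upward unit vector and $\kappa\ge0$ the molecular diffusivity. The last identity is Darcy's law, and for $\kappa=0$ the system is known as IPM. We pose it on $\Tp^2\times\R$, with horizontal coordinates $x_1,y$, height $z$, and no net flux through horizontal planes. The Muskat datum
\begin{equation}\label{datum}
\rho_0=\sgn(z-\gamma(x_1))
\end{equation}
places the heavier of two fluids on top.

Many weak solutions of IPM with this datum mix the two fluids in a growing zone. We prove that such a zone is also created by \emph{smooth} solutions of \eqref{ipm}, with no source term, and we identify it. It is governed by the case $\mu=1$ of the planar system
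\begin{equation}\label{macro}
\partial_t\bar\rho+\nabla\cdot(\bar\rho\bar v)+\mu\,\partial_z(\bar\rho^2)=0,\qquad \nabla\cdot\bar v=0,\qquad \bar v=-\nabla\bar p-\bar\rho e,
\end{equation}
which is Otto's relaxation of IPM, also called macroscopic IPM. A bounded $\bar\rho$ is an entropy solution of \eqref{macro} with datum $\rho_0$ if
\begin{equation}\label{entropy}
\iint \big[S(\bar\rho)(\partial_t\phi+\bar v\cdot\nabla\phi)+Q(\bar\rho)\partial_z\phi\big]+\int S(\rho_0)\phi(0)\ge0
\end{equation}
for all test functions $\phi\geq0$ and all convex $S\in C^2$, where $Q'(r)=2\mu rS'(r)$.

Our main result is Theorem \ref{main}. For every real analytic $\gamma$ it gives $T>0$ and smooth solutions $\rho_n$ of \eqref{ipm} on $[0,T]$, with $\kappa=0$ or with $\kappa=\kappa_n\to0$, such that $|\rho_n|\le1$, $\rho_n(0)\to\rho_0$ strongly, and
\[
\rho_n\rightharpoonup\bar\rho,\qquad |\rho_n|\to1,\qquad \rho_nv_n\rightharpoonup\bar\rho\bar v-(1-\bar\rho^2)e.
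\]
The limit is an entropy solution of macroscopic IPM with a mixing zone of height $4t+O(t^2)$, and it does not solve IPM. A second sequence converges strongly to a solution with a sharp interface. Between the two there are uncountably many other vanishing diffusion limits.

Smooth solutions of IPM exist for short times \cite{CGO}, and blow-up has recently been announced in \cite{Dai,Zheng}. C\'ordoba, Faraco and Gancedo \cite{CFG} showed that bounded weak solutions are not unique, using the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS}. Other active scalars and H\"older solutions were treated in \cite{Shv,IV}. Sz\'ekelyhidi \cite{Sz} computed the relaxation, which for densities $\pm1$ allows every mean flux $\bar\rho\bar v+f$ with $|2f+(1-\bar\rho^2)e|\le1-\bar\rho^2$, and he obtained mixing solutions for $\gamma=0$. Curved interfaces were reached in \cite{CCF,FS,CFM} and, with a viscosity jump, in \cite{LM}.

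These constructions admit many different mixing zones. The extreme flux $f=-(1-\bar\rho^2)e$ had been proposed by Otto \cite{Otto} on the basis of a relaxed variational scheme. Castro, Faraco and Gebhard \cite{CFGe} solved the resulting equation for analytic $\gamma$, and they mention vanishing diffusion as a selection criterion still to be explored. For $\kappa>0$, Menon and Otto \cite{MO} bound the mixing from above, and show that diffusion slows it down in a reduced model of Wooding \cite{W}. We know of no published result that obtains a mixing zone as a limit of smooth solutions of \eqref{ipm}.

The difficulty is that such solutions must stay regular for a fixed time, although they oscillate with amplitude one at a scale $\e\to0$ in an unstable regime. We let them oscillate in the direction $y$, on which the datum does not depend. Then the oscillations remain almost vertical, and the Hessian of the pressure is bounded independently of $\e$. This Hessian is the only coefficient that can make Lagrangian displacements grow exponentially.

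Several ingredients come from earlier work. The displacement equation reflects Otto's gradient flow structure, and Zheng \cite{Zheng} uses it backwards in time. Describing a relaxed flow by thin layers that share one pressure is an idea from Brenier's work on the Euler equations \cite{Br}. Correcting an approximate solution of high order follows Grenier \cite{Gr}. Solving \eqref{macro} for analytic level sets is the approach of \cite{CFGe}. We need a regularized version with uniform bounds, for which we give a short independent proof.

The result has limits. The initial values depend on $n$, and they converge in a uniformly local norm. A curved interface needs the third dimension. We do not obtain anomalous dissipation.

Section 2 outlines the argument. Section 3 writes IPM in layer coordinates and builds approximate solutions. Section 4 constructs the mixing zone and the layers that fill it. Section 5 passes to exact solutions and proves the main theorem, followed by some comments on its scope.

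\section{General strategy and notation}

\textbf{Notation:} Let $\Tp=\R/\mathbb Z$. We write $x=(x_1,z)\in\Omega=\Tp\times\R$ and $(x,y)\in D=\Omega\times\Tp$. On either domain, $\QQ$ is the $L^2$ projection onto gradients, $\PP=I-\QQ$, and Darcy's law reads
\[
v=\T\rho=-\PP(\rho e).
\]
The singular integral operator $\T$ annihilates functions of $z$ alone. On a horizontal Fourier mode $k\ne0$ it is a convolution in $z$ with a kernel bounded by $C|k|e^{-2\pi|k||z|}$. Hence it extends to bounded functions, it is bounded on the H\"older spaces $C_b^{j,1/2}$, and it maps $L^\infty$ to uniformly local $L^4$. It is also bounded on $L^2(\omega)$, where $\omega=1/\cosh(z-z_0)$, uniformly in $z_0$. For $\rho\in C_b^{1/2}$, $\T\rho$ is the only bounded divergence-free field with zero net flux that satisfies Darcy's law. We put
\[
\|f\|_{ul}=\sup_{z_0}\|f\|_{L^2(\omega)}.
\]

Let $\A$ be the class of bounded functions on $\Omega$ whose gradient lies in $H^\infty=\bigcap_sH^s$. For functions that also depend on time or on a label $Y\in\Tp$, membership in $\A$ or $H^\infty$ is understood to hold uniformly in $(Y,t)$, together with all derivatives in these variables. We fix an odd nondecreasing $\Sigma\in C^\infty(\R)$ with $\Sigma=1$ on $[1,\infty)$.

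\textbf{Layers:} We cut the fluid into thin sheets, alternately heavy and light, and almost parallel to the $(x_1,z)$ plane. To leading order they feel the same pressure and slide past one another, which produces \eqref{macro}. Away from the interface, the sheets of the minority fluid occupy a tiny fraction of the volume. Thus the initial density is close to $\rho_0$.

\textbf{Pressure Hessian:} If the sheets have period $\e$, the usual energy method amplifies errors by $e^{C/\e}$. In Lagrangian variables the loss is only a power of $\e^{-1}$, so an expansion of high order can be corrected to an exact solution.

\textbf{Parameters:} The initial interface has thickness $\eta$, which is also the order of the volume fraction of the minority sheets. The transition between two sheets has relative thickness $\delta$. We choose $\eta$, $\delta$, $\e$ and $\kappa$ in this order, each small in terms of the previous ones.

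\section{Porous media equation}

Throughout this section $U:\Tp\to[-1,1]$ is smooth and even. It gives the density of the sheet with label $Y$. On functions of $(x,Y,t)$, the operator $\nabla$ acts in $x$ only.

\subsection{Layer coordinates}

Let $h>0$, $V\in\R^2$ and $q$ be smooth functions of $(x,Y,t)$, even and $1$-periodic in $Y$, such that
\begin{equation}\label{cont}
\partial_th+\nabla\cdot(hV)=0,\qquad \int_\Tp h\,dY=1.
\end{equation}
Define the odd functions $X=\int_0^Yh\,dY'$ and $u=\partial_tX+V\cdot\nabla X$. For $\e^{-1}\in\mathbb N$ we obtain fields on $D$, of period $\e$ in $y$, by setting
\begin{equation}\label{fields}
\rho=U(Y),\qquad v=(V,\e u),\qquad p=q\qquad\text{at } y=\e X(x,Y,t).
\end{equation}
The average in $y$ of a function $f(x,Y,t)$ is then $\int fh\,dY$.

\begin{lemma}\label{coord}
The field $v$ is divergence free and transports $\rho$. Moreover
\[
v+\nabla_{x,y}p+\rho e=\Big(R_1-\frac{R_2\nabla X}{h},\ \frac{R_2}{\e h}\Big),
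\]
where
\[
R_1=V+\nabla q+Ue+\e^2u\nabla X,\qquad R_2=\partial_Yq+\e^2hu.
\]
\end{lemma}

\begin{proof}
By the definition of $u$, in the coordinates $(x,Y)$ particles move with velocity $(V,0)$. So they keep their label. By \eqref{cont} they also preserve the volume element $\e h\,dx\,dY$. The last formula follows from $\partial_yp=\partial_Yq/(\e h)$ and $\nabla_xp=\nabla q-\partial_Yq\,\nabla X/h$.
\end{proof}

\subsection{The layer system}

For $\e=0$, the equations $R_1=R_2=0$ say that the pressure does not depend on $Y$. This leads to
\begin{equation}\label{layer}
\partial_th+\nabla\cdot(hV)=0,\qquad V=\T m+(m-U)e,\qquad m=\int_\Tp Uh\,dY.
\end{equation}
Indeed $V=-\nabla p_0-Ue$, where $\nabla p_0=-\T m-me$. Note that $\nabla\cdot V=\partial_zm$, and that $\nabla V$ is independent of $Y$.

\begin{lemma}\label{wp}
Let $h(0)\in\A$ be even in $Y$, with $\inf h(0)>0$ and $\int h(0)\,dY=1$.
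\begin{itemize}
\item[(i)] For a short time, \eqref{layer} has a solution $h\in\A$ with the same properties. Suppose that $\|m\|_{C_b^3}\le M$ on $[0,T')$. Then $h$, $1/h$ and $\nabla h$ are bounded, $\nabla m$ is bounded in every $H^s$, and the solution continues past $T'$. These bounds involve no derivatives in $Y$ of $U$ or of $h(0)$.
\item[(ii)] Let $h$ be such a solution on $[0,T]$, and let $G\in H^\infty$ be even in $Y$, with $\nabla\cdot\int G\,dY=0$. Then
\[
\partial_t\theta+\nabla\cdot\big(\theta V+h(\T n+ne)\big)=\nabla\cdot G,\qquad n=\int_\Tp U\theta\,dY,
\]
has an even solution $\theta\in H^\infty$ on $[0,T]$ with $\theta(0)=0$ and $\int\theta\,dY=0$.
\end{itemize}
\end{lemma}

\begin{proof}
We begin with a priori estimates. The function $\int h\,dY-1$ solves a homogeneous continuity equation with velocity $\T m+me$, so it stays zero. The bound on $m$ controls $V$ in $C_b^2$. Integration along characteristics then controls $h$, $1/h$ and $\nabla h$.

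For $1\le|\alpha|\le s+1$, the function $g=\partial_x^\alpha h$ satisfies
\[
\partial_tg+V\cdot\nabla g+h\,\partial_x^\alpha\partial_zm=r.
\]
By the usual product estimate, for each $Y$,
\[
\|r\|_{L^2}\le C\big(\|\nabla h\|_\infty\|\nabla m\|_{H^s}+\|\nabla V\|_\infty\|\nabla h\|_{H^s}\big).
\]
The third term of the equation has one derivative too many. It disappears when we multiply by $g/h$ and integrate in $Y$, because
\begin{equation}\label{cancel}
\int_\Tp g\,\partial_x^\alpha\partial_zm\,dY=\partial_x^\alpha\partial_zm\int_\Tp g\,dY=0.
\end{equation}
Since $\|\nabla m\|_{H^s}\le\|\nabla h\|_{L^2_YH^s}$, the energy $\sum_\alpha\iint g^2/h$ obeys a linear Gronwall inequality. Once $m$ is controlled, \eqref{layer} is for each $Y$ a scalar equation with known coefficients. This bounds $\nabla h$ in $L^\infty_YH^{s-1}$, and it gives evenness and smoothness in $(Y,t)$.

To construct the solution, add $\nu\Delta h$ to the right side of \eqref{layer}. The resulting semilinear parabolic problem is locally solvable in $h(0)+L^\infty_YH^s$, and it preserves positivity and $\int h\,dY=1$. The new term contributes at most $C\nu\iint g^2$ to the energy estimate. All the coefficients in that estimate are controlled by
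\[
\|\nabla h\|_{L^2_YH^4}+\|\nabla h\|_{L^\infty_YH^3}+\|h\|_\infty+\|1/h\|_\infty .
\]
So this quantity, and with it the higher norms, stays bounded for a time independent of $\nu$. Along a sequence $\nu\to0$ the functions $m$ converge locally. Then $h$ converges for each $Y$, by the scalar equation. This proves (i).

In (ii), $\int\theta\,dY$ solves the same homogeneous continuity equation, and so it vanishes. After applying $\partial_x^\alpha$, the only term of excessive order is $h\,\partial_x^\alpha\partial_zn$. It cancels against $\partial_x^\alpha\theta/h$ as in \eqref{cancel}. We obtain linear estimates in $L^2_YH^s$ on all of $[0,T]$, and conclude as before.
\end{proof}

\subsection{Approximate solutions}

\begin{Prop}\label{approx}
Let $h$ be a solution of \eqref{layer} on $[0,T]$ as in Lemma \ref{wp}, and let $N\ge1$. For small $\e$ there are smooth fields $(\rho^a,v^a,p^a)$ on $D$, of period $\e$ in $y$, with the following properties.
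\begin{itemize}
\item[(i)] $v^a$ is divergence free, has zero net flux and transports $\rho^a$. Moreover $|\rho^a|\le1$.
\item[(ii)] As functions of $(x,y/\e,t)$, the fields $\rho^a$, $(v^a_x,v^a_y/\e)$ and $\nabla^2p^a$ are bounded with all their derivatives, uniformly in $\e$.
\item[(iii)] In the same variables, $R=v^a+\nabla p^a+\rho^ae$ is $O(\e^{2N+1})$ in every $H^s$, uniformly in $t$.
\item[(iv)] As $\e\to0$, the averages in $y$ of $\rho^a$, $(\rho^a)^2$ and $\rho^av^a$ converge uniformly to $m$, $\int U^2h\,dY$ and $(\int UhV\,dY,0)$. The average of $\rho^a(0)$ equals $m(0)$.
\end{itemize}
\end{Prop}

\begin{proof}
We solve \eqref{cont} and $R_1=R_2=0$ in formal powers of $\e^2$. A subscript $j$ denotes the coefficient of $\e^{2j}$. Order zero is the given solution $(h_0,V_0)$, with $q_0=p_0$. Observe that $\nabla X_0$, $\partial_tX_0$ and $u_0$ belong to $H^\infty$.

For $j\ge1$, the equations $R_1=R_2=0$ give
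\[
q_j=\pi_j(x,t)-\int_0^Y(hu)_{j-1}\,dY',\qquad V_j=-\nabla q_j-(u\nabla X)_{j-1},
\]
with $\pi_j$ free. The integral is periodic and even in $Y$, because its integrand is periodic and odd. Consequently
\[
(hV)_j=h_jV_0-h_0\nabla\pi_j+K_j,
\]
where $K_j\in H^\infty$ is even and is determined by the lower orders.

Let $\bar K_j=\int K_j\,dY$. Let $h_j$ be the solution given by Lemma \ref{wp}(ii) for $G=h_0\QQ\bar K_j-K_j$. This choice is allowed, since $\int G\,dY=-\PP\bar K_j$. With $n=\int Uh_j\,dY$, define $\pi_j$ by
\[
\nabla\pi_j=\QQ\bar K_j-\T n-ne=\QQ(\bar K_j-ne).
\]
Then
\[
\partial_th_j+\nabla\cdot(hV)_j=0,\qquad\int h_j\,dY=0,\qquad\int(hV)_j\,dY=\PP(\bar K_j-ne).
\]
The functions $h_j$, $V_j$, $u_j$ and $\nabla q_j$ lie in $H^\infty$, so the induction continues.

Now truncate as follows:
\[
h^a=\sum_{j\le N}\e^{2j}h_j,\qquad h^aV^a=\sum_{j\le N}\e^{2j}(hV)_j,\qquad q^a=\sum_{j\le N}\e^{2j}q_j.
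\]
For small $\e$, $h^a$ is bounded below, \eqref{cont} holds exactly, and $R_1,R_2=O(\e^{2N+2})$ in every $H^s$. Define the fields by \eqref{fields}. Lemma \ref{coord} gives (i) and (iii). The flux vanishes because $\int h^aV^a\,dY$ is the sum of $\T m$ and a divergence-free $L^2$ field.

The change of variables $Y\mapsto y/\e$ is smooth, uniformly in $\e$. We have
\[
p^a=p_0(x,t)+\e^2P(x,y/\e,t),
\]
where the derivatives of $P$ of positive spatial order are uniformly bounded. This gives (ii). Finally, (iv) follows from the formula for averages and from $h_j(0)=0$ for $j\ge1$.
\end{proof}

\section{The construction}

\subsection{The mixing zone}

Let $\gamma:\Tp\to\R$ be real analytic, $\mu\in\{0,1\}$ and $0<\eta<1$. Let $B(\zeta,t)$ be the smooth nondecreasing solution of
\[
\partial_tB+2\mu B\,\partial_\zeta B=0,\qquad B(\zeta,0)=(1-\eta)\Sigma(\zeta/\eta).
\]
It is locally constant for $|\zeta|>\eta+2t$. We have $\partial_\zeta B\le C/\eta$, and also $\partial_\zeta B\le1/(2t)$ if $\mu=1$.

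Let $\Lambda_{s,t}$ send the position of a characteristic at time $t$ to its position at time $s\le t$. The characteristics are the lines $\zeta+2\mu tB(\zeta,0)$, so
\begin{equation}\label{jac}
s/t\le\Lambda_{s,t}'\le1.
\end{equation}

Fix $\chi\in C_c^\infty(\R)$ with $\chi=1$ on $[-3,3]$ and $\|\gamma\|_\infty\|\chi'\|_\infty\le1/2$. We look for a solution of \eqref{macro} in the form
\begin{equation}\label{ansatz}
\bar\rho^\eta(x_1,\zeta+\varphi(x_1,\zeta,t),t)=B(\zeta,t),\qquad \varphi|_{t=0}=\varphi_0=\gamma(x_1)\chi(\zeta).
\end{equation}
Write $\bar v=(-\partial_z\psi,\partial_1\psi)$, so that $\Delta\psi=-\partial_1\bar\rho^\eta$. Put $\Psi=\psi(x_1,\zeta+\varphi)$ and $W=(a,b)=(\partial_1\varphi,\partial_\zeta\varphi)$. In the variables $(x_1,\zeta)$, Darcy's law becomes
\begin{equation}\label{ell}
\nabla\cdot\big(A(W)\nabla\Psi+B\,(b,-a)\big)=0,\qquad
A(W)=\begin{pmatrix}1+b&-a\\-a&\frac{1+a^2}{1+b}\end{pmatrix}.
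\end{equation}
The normal velocity satisfies $\bar v_z-a\bar v_1=\partial_1\Psi$. Therefore \eqref{macro} holds as soon as
\begin{equation}\label{evol}
\partial_t\varphi+2\mu B\,\partial_\zeta\varphi=\partial_1\Psi.
\end{equation}
To see this, apply $D_t=\partial_t+(\bar v+2\mu\bar\rho^\eta e)\cdot\nabla$ to the identity $z=\zeta+\varphi$. Equation \eqref{evol} gives $D_t\zeta=2\mu B$, and hence $D_t\bar\rho^\eta=0$.

To get bounds independent of $\eta$ we must not differentiate $B$. We use the complex Banach algebra
\[
E=C_0(\R_\zeta;H^1(\Tp))\cap L^2(\R_\zeta;H^2(\Tp)),
\]
on which multiplication by $B$ has norm at most one.

\begin{lemma}\label{elliptic}
There is $r_*>0$ with the following property. On the $r_*$-neighborhood in $E$ of the horizontal translates of $\nabla\varphi_0$, equation \eqref{ell} defines a holomorphic map $\N_t:W\mapsto\nabla\Psi\in E$. This map commutes with horizontal translations, and it is bounded uniformly in $\eta$ and $t$.
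\end{lemma}

\begin{proof}
The matrix $A_0=A(\nabla\varphi_0)$ is smooth and uniformly elliptic. For $f\in E$, let $\nabla\Psi\in L^2$ solve $\nabla\cdot(A_0\nabla\Psi+f)=0$. Differentiating twice in $x_1$ bounds $\nabla\Psi$ in $L^2_\zeta H^2$.

Let $\sigma=A_0\nabla\Psi+f$. Since $\partial_\zeta\sigma_2=-\partial_1\sigma_1$ and $\partial_\zeta\partial_1\Psi=\partial_1\partial_\zeta\Psi$, both $\sigma_2$ and $\partial_1\Psi$ are bounded in $H^1_\zeta H^1\subset C_0H^1$. The remaining derivative $\partial_\zeta\Psi$ is recovered algebraically from these two and from $f$. Thus $\|\nabla\Psi\|_E\le C\|f\|_E$.

Near $\nabla\varphi_0$ the map $W\mapsto A(W)-A_0\in E$ is holomorphic, and a Neumann series solves \eqref{ell}. Translation invariance follows from uniqueness, because $B$ does not depend on $x_1$.
\end{proof}

\begin{Prop}\label{zone}
There are $T,C>0$, depending only on $\gamma$, such that \eqref{macro} has a solution $\bar\rho^\eta\in\A$ on $[0,T]$ of the form \eqref{ansatz}, with
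\[
|\partial_t\varphi|\le C,\qquad|\nabla(\varphi-\varphi_0)|\le Ct\le1/4.
\]
Moreover $\partial_1\varphi$ is holomorphic in $x_1$ and bounded by $C$ in a strip that does not depend on $\eta$.
\end{Prop}

\begin{proof}
We take $t\le1$, so that $B$ is locally constant on the support of $\chi'$. Then $G_0=-2\mu B\partial_\zeta\varphi_0$ is smooth, uniformly in $\eta$. Equation \eqref{evol} reads
\begin{equation}\label{duh}
\varphi(t)=\varphi_0+\int_0^t(\partial_1\Psi+G_0)(s)\circ\Lambda_{s,t}\,ds.
\end{equation}
Taking the gradient, we find that $w=\nabla(\varphi-\varphi_0)$ must be a fixed point of
\[
\mathcal F(w)(t)=\int_0^t\mathcal S_{s,t}\big[\partial_1\N_s(\nabla\varphi_0+w(s))+\nabla G_0\big]ds,
\]
where $\mathcal S_{s,t}(g_1,g_2)=(g_1\circ\Lambda_{s,t},\Lambda'_{s,t}\,g_2\circ\Lambda_{s,t})$. By \eqref{jac}, the norm of $\mathcal S_{s,t}$ on $E$ is at most $(t/s)^{1/2}$. Conversely, a fixed point defines $\varphi$ through \eqref{duh}.

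Let $E_r$ consist of the $g\in E$ for which $\tau\mapsto g(\cdot+\tau,\cdot)$ extends to a bounded holomorphic $E$-valued function on $|\operatorname{Im}\tau|<r$. Let $\|g\|_r$ be the supremum of its norm. Cauchy's estimate gives $\|\partial_1g\|_{r}\le\|g\|_{r'}/(r'-r)$ for $r<r'$.

Choose $r_0\le1$ so that $\gamma$ is holomorphic in a strip wider than $r_0$, and so that $\|\nabla\varphi_0(\cdot+i\tau)-\nabla\varphi_0\|_E\le r_*/4$ for $|\tau|\le r_0$. As in \cite{As,Ca}, we put $d=r_0-r-\beta t$ with $\beta$ large, and use the norm
\[
\|w\|_*=\sup_{r>0,\ d>0}\big(\|w(t)\|_r+d^{1/2}\|\partial_1w(t)\|_r\big).
\]
We work in the ball $\|w\|_*\le r_*/4$. There Lemma \ref{elliptic} bounds the first two derivatives of $\N_s$. Translation invariance gives $\partial_1\N_s(W)=D\N_s(W)\partial_1W$. Writing $\mathcal M(w)$ for the bracket in $\mathcal F$, we deduce that
\[
\|\mathcal M(w)\|_r\le Cd^{-1/2},\qquad\|\mathcal M(w)-\mathcal M(w')\|_r\le Cd^{-1/2}\|w-w'\|_*.
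\]
By Cauchy's estimate with $r'=r+d/2$, the same bounds hold for $\partial_1\mathcal M$ with $d^{-3/2}$ in place of $d^{-1/2}$. Splitting the integrals at $s=t/2$ and using $\beta t\le1$, we get
\[
\int_0^t\frac{(t/s)^{1/2}\,ds}{(d+\beta(t-s))^{1/2}}\le\frac C\beta,\qquad
\int_0^t\frac{(t/s)^{1/2}\,ds}{(d+\beta(t-s))^{3/2}}\le\frac C{\beta d^{1/2}}.
\]
So for $\beta$ large, independent of $\eta$, the map $\mathcal F$ is a contraction of the ball. Its fixed point is real, and it satisfies $\|w(t)\|_{r_0/4}\le Ct$ for $t\le r_0/(2\beta)$. After decreasing $T$, the stated bounds on $\varphi$ hold and $1+\partial_\zeta\varphi\ge1/4$. Hence \eqref{ansatz} defines a $C^1$ solution of \eqref{macro}, with
\begin{equation}\label{lip}
|\nabla\bar\rho^\eta|\le C\|\partial_\zeta B\|_\infty.
\end{equation}

It remains to see that this solution is smooth. Its initial value is $(1-\eta)\Sigma((z-\gamma)/\eta)$. The standard energy method gives a local solution $\tilde\rho\in\A$ with this datum, which obeys
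\[
\frac d{dt}\|\nabla\tilde\rho\|_{H^s}\le C\big(\|\nabla\tilde\rho\|_\infty+\|\nabla\T\tilde\rho\|_\infty\big)\|\nabla\tilde\rho\|_{H^s}.
\]
By the logarithmic estimate for singular integrals, it continues for as long as $\nabla\tilde\rho$ is bounded. An $L^2$ estimate for the difference shows that $\tilde\rho=\bar\rho^\eta$. By \eqref{lip}, $\tilde\rho$ therefore reaches time $T$.
\end{proof}

We now let $\eta\to0$. The functions $\varphi$ are uniformly Lipschitz, so they converge locally uniformly along a sequence. The profiles $B$ converge to $\sgn\zeta$ if $\mu=0$, and to $\max\{-1,\min\{1,\zeta/2t\}\}$ if $\mu=1$. Hence, along this sequence,
\begin{equation}\label{etalimit}
\sup_{t\le T}\|\bar\rho^\eta-\bar\rho_{(\mu)}\|_{ul}\to0,
\end{equation}
where $\bar\rho_{(\mu)}$ is given by \eqref{ansatz} with the limit functions. The velocities converge in the same norm. Thus $\bar\rho_{(\mu)}$ has datum \eqref{datum} and satisfies \eqref{entropy} with equality.

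The function $\bar\rho_{(0)}=\sgn(z-\varphi(x_1,0,t))$ is a weak solution of IPM with an analytic interface. The function $\bar\rho_{(1)}$ satisfies $|\nabla\bar\rho_{(1)}|\le C/t$. Its mixing zone $\{|\bar\rho_{(1)}|<1\}$ lies between two analytic graphs at vertical distance $4t+O(t^2)$.

If $\gamma=0$ we simply take $\varphi=0$. In that case $T$ is arbitrary, and $\bar\rho_{(1)}$ is Otto's rarefaction wave.

\subsection{Filling the zone with layers}

Put $U_0=\sgn\cos2\pi Y$ and $U_\delta=\Sigma(\delta^{-1}\cos2\pi Y)$. Both have mean zero, and they differ on a set of measure $O(\delta)$.

\begin{Prop}\label{fill}
Let $\bar\rho\in\A$ solve \eqref{macro} with $\mu=1$ on $[0,T]$, and assume that $\sup|\bar\rho|<1$. For small $\delta$, the solution $h^\delta$ of \eqref{layer} with $U=U_\delta$ and $h^\delta(0)=1+U_\delta\bar\rho(0)$ exists on $[0,T]$. It is bounded uniformly in $\delta$, and $m^\delta\to\bar\rho$ in $C([0,T];C_b^3)$ as $\delta\to0$.
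\end{Prop}

\begin{proof}
The function $h^0=1+U_0\bar\rho$ is bounded below. It solves \eqref{layer} with $U=U_0$ and $m=\bar\rho$. Indeed, its flux is
\[
h^0V^0=h^0\bar v+U_0(\bar\rho^2-1)e,
\]
so that \eqref{layer} is $U_0$ times \eqref{macro}.

Set $\theta=h^\delta-h^0$ and $n=m^\delta-\bar\rho$. Initially $\|n\|_{C_b^3}=O(\delta)$. Consider a time interval on which $\|n\|_{C_b^3}\le1$. There the bounds of Lemma \ref{wp}(i) hold uniformly in $\delta$. We have $\int\theta\,dY=0$ and $|n|\le\|\theta\|_{L^2_Y}+C\delta$, and
\[
\partial_t\theta+\nabla\cdot(\theta V^\delta)+h^0\partial_zn+\big(\T n+(n+U_0-U_\delta)e\big)\cdot\nabla h^0=0.
\]
Multiply by $\omega\theta/h^0$ and integrate. The term with $\partial_zn$ cancels as in \eqref{cancel}. Hence $\mathcal E=\iint\omega\theta^2/h^0$ satisfies $\mathcal E'\le C(\mathcal E+\delta)$ and $\mathcal E(0)\le C\delta$, uniformly in $z_0$.

It follows that $\|n\|_{ul}\le C\delta^{1/2}$. Since $n$ is bounded in $C_b^4$, interpolation gives $\|n\|_{C_b^3}\to0$. For small $\delta$ the assumed bound therefore improves itself, and the solution reaches time $T$.
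\end{proof}

\section{From layers to smooth solutions}

We first correct the approximate solutions. The point of the next statement is that only $M$ enters through an exponential, while the large quantity $L$ enters through a fixed power.

\begin{Prop}\label{stab}
Let $(\rho^a,v^a,p^a)$ satisfy property (i) of Proposition \ref{approx}, and let $\rho^a$, $v^a$, $\nabla p^a$ be bounded with all their derivatives. Let $\Phi^a$ be the flow of $v^a$, and set
\[
F=D\Phi^a,\qquad H=(\nabla^2p^a)\circ\Phi^a,\qquad\tilde R=(v^a+\nabla p^a+\rho^ae)\circ\Phi^a.
\]
Assume that on $[0,T]$, for some $L\ge2$,
\[
\|H\|_\infty\le M,\qquad\|F\|_{C^1_tC_b^5}+\|H\|_{C_tC_b^5}\le L,\qquad\|\tilde R\|_{C_tH^5}\le\sigma.
\]
There are an absolute constant $K$ and a constant $C=C(M,T)$ such that the following holds. If $CL^K\sigma\le1$, then IPM has a smooth solution on $[0,T]$ with datum $\rho^a(0)$, whose flow is $\Phi^a+\Xi$ with $\|\Xi\|_{C^1_tH^5}\le CL^K\sigma$.
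\end{Prop}

\begin{proof}
We write $\lesssim$ for inequalities up to a factor $C(M,T)L^K$, with $K$ absolute. Since $\det F=1$, we also have $\|F^{-1}\|_{C^1_tC^5_b}\lesssim1$.

\emph{The equation for $\Xi$.} We seek $\Phi=\Phi^a+\Xi$ with $\Xi(0)=0$, and a function $\tilde p$, such that
\begin{equation}\label{lag}
D\Phi^T(\dot\Phi+\rho^a(0)e)+\nabla\tilde p=0,\qquad\det D\Phi=1.
\end{equation}
Let $\ell=(\nabla p^a)\circ\Phi^a$. Then $\dot\Phi^a+\rho^a(0)e=\tilde R-\ell$, and
\[
D\Phi^T\ell=\nabla(p^a\circ\Phi^a+\Xi\cdot\ell)-F^TH\Xi.
\]
So the first equation in \eqref{lag} says that
\[
F^T(\dot\Xi+H\Xi)+F^T\tilde R+D\Xi^T(\dot\Xi+\tilde R)
\]
is a gradient. By the Piola identity,
\begin{gather*}
\det D\Phi-1=\nabla\cdot\big(F^{-1}\Xi+J(\Xi)\big),\\
J(\Xi)=\int_0^1[\cof(F+\tau D\Xi)-\cof F]^T\Xi\,d\tau.
\end{gather*}
It is thus enough to solve
\begin{equation}\label{lin}
\PP\big[F^T(\dot\Xi+H\Xi)-f\big]=0,\qquad\nabla\cdot(F^{-1}\Xi-g)=0,\qquad\Xi(0)=0,
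\end{equation}
with
\begin{equation}\label{nonlin}
f=-F^T\tilde R-\PP\big[D\Xi^T(\dot\Xi+\tilde R)\big],\qquad g=-\QQ J(\Xi).
\end{equation}

\emph{The linear problem.} Let $f\in C_tH^5$ and $g\in C^1_tH^5$ be given, with $g(0)=0$. Put $\Xi=F(\xi+g)$, $G=F^TF$ and $S=F^T\dot F+F^THF$. Then \eqref{lin} becomes
\[
\PP(G\dot\xi+S\xi-f')=0,\qquad\nabla\cdot\xi=0,\qquad f'=f-G\dot g-Sg.
\]
By the Lax--Milgram lemma and differentiation, $\PP G$ is invertible on the divergence-free fields in $H^j$ for $j\le5$, and the norm of its inverse is $\lesssim1$. So $\xi$ solves a linear ordinary differential equation in $H^5$, and
\[
\|\dot\xi\|_{H^j}\lesssim\|\xi\|_{H^j}+\|f'\|_{H^j}.
\]

For $|\alpha|=j$, the field $\xi_\alpha=\partial^\alpha\xi$ is divergence free. It solves the same equation with $f'$ replaced by
\[
f_\alpha=\partial^\alpha f'-[\partial^\alpha,G]\dot\xi-[\partial^\alpha,S]\xi .
\]
We have $\|f_\alpha\|_{L^2}\lesssim\|f'\|_{H^j}+\|\xi\|_{H^{j-1}}$, where the last term is absent for $j=0$. Testing the equation with $\xi_\alpha$ gives
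\[
\frac12\frac d{dt}\|F\xi_\alpha\|_{L^2}^2=-\int HF\xi_\alpha\cdot F\xi_\alpha+\int f_\alpha\cdot\xi_\alpha.
\]
The Gronwall factor is only $e^{MT}$. Induction on $j$ yields
\begin{equation}\label{linest}
\|\Xi\|_{C^1_tH^5}\lesssim\|f\|_{C_tH^5}+\|g\|_{C^1_tH^5}.
\end{equation}

\emph{The nonlinear problem.} The terms \eqref{nonlin} lose no derivative. Indeed,
\begin{align*}
\|\PP w\|_{H^5}&\le C(\|w\|_{L^2}+\|\operatorname{curl}w\|_{H^4}),\\
\|\QQ w\|_{H^5}&\le C(\|w\|_{L^2}+\|\nabla\cdot w\|_{H^4}).
\end{align*}
The curl of $D\Xi^T(\dot\Xi+\tilde R)$ is bilinear in $D\Xi$ and $D(\dot\Xi+\tilde R)$. Also,
\[
\nabla\cdot J(\Xi)=\cof D\Xi:F+\det D\Xi.
\]
Since $H^4$ is an algebra, on a ball of radius $r\le1$ in $C^1_tH^5$ the map $\Xi\mapsto(f,g)$ has Lipschitz constant $\lesssim r+\sigma$, in the norms of \eqref{linest}. Its value at $0$ has size $\lesssim\sigma$. If $\sigma$ is as small as in the statement, the contraction principle gives a solution with $\|\Xi\|_{C^1_tH^5}\lesssim\sigma$.

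The map $\Phi\circ(\Phi^a)^{-1}$ is $C^1$-close to the identity, so $\Phi$ is a volume-preserving $C^3$ diffeomorphism. By \eqref{lag}, the fields $\rho=\rho^a(0)\circ\Phi^{-1}$ and $v=\dot\Phi\circ\Phi^{-1}$ solve IPM. The net flux vanishes because $v-v^a\in L^2$. Finally, higher H\"older norms propagate in the usual way while $\nabla\rho$ and $\nabla v$ are bounded, so the solution is smooth.
\end{proof}

Next we turn to diffusion.

\begin{lemma}\label{diff}
For $\kappa>0$, every bounded smooth datum gives a global smooth solution $\rho^\kappa$ of \eqref{ipm}. It obeys the maximum principle, and it depends continuously on the datum in $L^\infty$. If IPM has a solution $\rho$ on $[0,T]$ with the same datum and with bounded derivatives, then $\sup_{t\le T}\|\rho^\kappa-\rho\|_{ul}\le C\kappa$, where $C$ depends on $\rho$ and $T$.
\end{lemma}

\begin{proof}
For $t\le1$, the operator $\nabla e^{t\Delta}$ maps uniformly local $L^4$ to $L^\infty$ with norm at most $Ct^{-7/8}$. So Duhamel's formula is a contraction in $L^\infty$, on a time interval that depends only on $\kappa$ and $\|\rho^\kappa\|_\infty$. Parabolic regularity and the maximum principle give the first assertions.

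The difference $\theta=\rho^\kappa-\rho$ is bounded and solves
\[
\partial_t\theta+(v+\T\theta)\cdot\nabla\theta+\T\theta\cdot\nabla\rho=\kappa\Delta\theta+\kappa\Delta\rho.
\]
Test this with $\omega\theta$, and use $|\nabla\omega|+|\Delta\omega|\le C\omega$ and the bound for $\T$ on $L^2(\omega)$. For $\kappa\le1$ we get
\[
\frac d{dt}\|\theta\|^2_{L^2(\omega)}\le C\|\theta\|^2_{L^2(\omega)}+C\kappa^2,
\]
and the estimate follows.
\end{proof}

From now on, $\rightharpoonup$ denotes weak convergence in $L^2_{loc}(D)$, uniformly in $t\in[0,T]$. Planar functions are regarded as functions on $D$ that do not depend on $y$.

\begin{theorem}\label{realize}
Let $\bar\rho\in\A$ solve \eqref{macro} with $\mu=1$ on $[0,T]$, and assume that $\sup|\bar\rho|<1$. There are smooth solutions $\rho_n$ of IPM on $D\times[0,T]$, with $|\rho_n|\le1$, such that
\begin{equation}\label{conv}
\rho_n\rightharpoonup\bar\rho,\qquad\rho_nv_n\rightharpoonup\bar\rho\bar v-(1-\bar\rho^2)e,\qquad\sup_{t\le T}\|1-\rho_n^2\|_{ul}\to0.
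\end{equation}
The average of $\rho_n(0)$ in $y$ converges uniformly to $\bar\rho(0)$. If $\bar\rho$ does not depend on $x_1$, then neither does $\rho_n$.
\end{theorem}

\begin{proof}
Fix a small $\delta$, and apply Proposition \ref{approx} to the solution $h^\delta$ of Proposition \ref{fill}. In the variables $(x,y/\e)$, the flow of $v^a$ has uniformly bounded derivatives, by property (ii). Hence the hypotheses of Proposition \ref{stab} hold with $M$ independent of $\e$, and with
\[
L=C\e^{-6},\qquad\sigma=C\e^{2N-4}.
\]
The constants depend on $N$ and $\delta$, but the exponent $K$ does not. Take $N$ with $2N-4\ge6K+2$. For small $\e$ we obtain an exact solution with $\|\Xi\|_{C^1_tH^5}\le C\e^2$. The gradients of $\rho^a$ and $v^a$ are $O(\e^{-1})$, so
\[
\|\rho-\rho^a\|_\infty+\|v-v^a\|_\infty\le C\e.
\]

As $\e\to0$, the weak limits of $\rho$, $\rho^2$ and $\rho v$ are therefore those listed in Proposition \ref{approx}(iv). Moreover
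\[
\int U_\delta h^\delta V^\delta\,dY=m^\delta\T m^\delta+\Big((m^\delta)^2-\int U_\delta^2h^\delta\,dY\Big)e,
\]
and $\int U_\delta^2h^\delta\,dY=1-O(\delta)$. By Proposition \ref{fill}, we obtain \eqref{conv} by letting $\delta\to0$, with $\e$ small in terms of $\delta$. The diagonal argument is legitimate because $\rho$ and $\rho v$ are bounded in $\|\cdot\|_{ul}$. Finally, every step can be carried out among functions independent of $x_1$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{main}
Let $\gamma:\Tp\to\R$ be real analytic and let $\rho_0=\sgn(z-\gamma(x_1))$. Let $T>0$, the entropy solution $\bar\rho_{(1)}$ of macroscopic IPM, and the sharp interface solution $\bar\rho_{(0)}$ of IPM be those of Section 4.1. There is a sequence $\kappa_n^*>0$, tending to zero, such that the following holds whenever $0\le\kappa_n\le\kappa_n^*$.

In each of the cases below there are smooth solutions $\rho_n$ of \eqref{ipm} on $D\times[0,T]$, with $\kappa=\kappa_n$, such that
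\[
|\rho_n|\le1,\qquad\|\rho_n(0)-\rho_0\|_{ul}\to0.
\]
\begin{itemize}
\item[(a)] The solutions satisfy \eqref{conv} with $\bar\rho=\bar\rho_{(1)}$. No subsequence converges strongly, and the limit is not a weak solution of IPM.
\item[(b)] The solutions converge strongly: $\sup_{t\le T}\|\rho_n-\bar\rho_{(0)}\|_{ul}\to0$.
\item[(c)] If $\kappa_n>0$, then along a subsequence $\rho_n$ converges weakly to any prescribed member of a certain uncountable family of distinct functions.
\end{itemize}
If $\gamma=0$, then $T$ is arbitrary and all these solutions are two-dimensional.
\end{theorem}

\begin{proof}
Consider first $\kappa_n=0$. For (b), take the solutions $\bar\rho^\eta$ of Proposition \ref{zone} with $\mu=0$, and use \eqref{etalimit}.

For (a), take $\mu=1$. Since $|\bar\rho^\eta|\le1-\eta$, Theorem \ref{realize} applies to each $\bar\rho^\eta$. By \eqref{etalimit}, a diagonal sequence satisfies \eqref{conv} with $\bar\rho=\bar\rho_{(1)}$. To check the initial values, note that $|\rho_0|=1$ and $|\rho_n|\le1$, so that
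\[
\int_\Tp|\rho_n(0)-\rho_0|\,dy=1-\rho_0\int_\Tp\rho_n(0)\,dy.
\]
The right side can be made uniformly close to $|\bar\rho^\eta(0)-\rho_0|$, which tends to zero in $\|\cdot\|_{ul}$. Thus the initial values converge strongly.

No subsequence converges strongly on $D\times[0,T]$, because $|\rho_n|\to1$ while $|\bar\rho_{(1)}|<1$ in the mixing zone. The limit does not solve IPM, because it solves \eqref{macro} with $\mu=1$ and $\partial_z(\bar\rho_{(1)}^2)\ne0$.

By Lemma \ref{diff} we can choose $\kappa_n^*\le1/n$ so that, for $\kappa\le\kappa_n^*$, diffusion changes the $n$-th density, velocity and flux of both sequences by at most $1/n$ in $\|\cdot\|_{ul}$. This proves (a) and (b) in general.

For (c), choose $\phi\in C_c^\infty(D)$ such that
\[
c_0=\int\bar\rho_{(0)}(T)\phi<c_1=\int\bar\rho_{(1)}(T)\phi,
\]
and fix $c\in(c_0,c_1)$. Join the $n$-th initial values of (a) and (b) by a segment. All the data on this segment are bounded by one, and they converge to $\rho_0$ uniformly along it.

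Since $\kappa_n>0$, the number $\int\rho(T)\phi$ varies continuously along the segment, by Lemma \ref{diff}. For large $n$ it takes the value $c$. The corresponding solutions have time derivatives bounded in $H^{-2}_{loc}$. So a subsequence converges weakly, uniformly in time, to a function $\rho^c$ with $\int\rho^c(T)\phi=c$. The functions $\rho^c$ are distinct, and they form the required family.

If $\gamma=0$, then $\bar\rho^\eta=B$ is defined for all times and does not depend on $x_1$. The solutions then depend only on $(y,z,t)$.
\end{proof}

\begin{remark}
For $\gamma=0$, the limit in (a) is $\max\{-1,\min\{1,z/2t\}\}$. Its edges travel at speed $2$, the largest speed allowed for one-dimensional subsolutions \cite{Sz}. Hence small diffusion does not enforce a lower speed for all small perturbations of the interface. This does not contradict the slowdown proved in \cite{MO} for Wooding's model. Our data contain thin sheets of each fluid at all heights inside the other, and $\kappa_n$ is so small that these sheets survive.
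\end{remark}

\begin{remark}
We close with what the method does not give. Diffusion is negligible on the sheets, so the variance lost in the weak limit in (a) is stored in oscillations and is not dissipated. Also, the bound on $\nabla^2p$ requires $\partial_z\rho=-\Delta p$ to be bounded, which means that sheets of period $\e$ may tilt only by $O(\e)$. In the plane, the flow induced by a curved interface would in general tilt them by a fixed angle. If sheets of all periods were superposed in one datum, the coarse ones would do the same to the fine ones. We therefore do not settle the planar problem for a curved interface, nor the case of a single datum independent of $\kappa$.
\end{remark}

\end{document}
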